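\documentclass[twoside,a4paper,11pt]{amsart}

\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{\sc Remark}
\newtheorem{example}{\sc Example}
\newtheorem*{notation}{\sc Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\kk}{\Bbbk}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\BB}{\mathcal{B}}
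\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\lc}{lc}
\DeclareMathOperator{\Wh}{Wh}

\title{Aspherical manifolds with few critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the order of growth of the least number of critical points of a Morse function on a closed aspherical $n$-manifold: it is linear in $n$. More precisely, in every dimension there is a closed aspherical manifold with a Morse function that has at most $89$ critical points of each index. Our examples are torus bundles. A sieve provides monodromies whose exterior powers have eigenvalues of bounded multiplicity modulo every prime. We then show that modules over the resulting group rings satisfy generation and cancellation theorems with bounds that do not depend on the dimension.
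\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The search for Morse functions with as few critical points as possible is one of the oldest themes of differential topology. For simply connected closed manifolds of dimension at least six it was completed by S. Smale \cite{Smale}: the minimum can be read off from integral homology. In the presence of a fundamental group $\pi$, it becomes a question about free chain complexes over $\Z[\pi]$, see \cite{Sharko,Damian}. Aspherical manifolds are the extreme case, since their Morse complex is a free resolution of the trivial module. This forces some complexity.

\begin{theorem*}[see \cite{CampagnoloSauer}]
A Morse function on a closed aspherical $n$-manifold has a critical point of every index $0, 1, \dots, n$.
\end{theorem*}

How much complexity is really forced? Let $\mu(n)$ be the least number of critical points of a Morse function on a closed aspherical $n$-manifold, the minimum being taken over all such manifolds. The theorem above and the example of the torus give
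\[
n+1 \leq \mu(n) \leq 2^n~.
\]
Products of aspherical $3$-manifolds of Heegaard genus two lower the base of the exponential from $2$ to $6^{1/3}$. We know of no subexponential upper bound in the literature. In this paper we close the gap, up to a constant factor.

\medskip

\textbf{Lower bounds.} Much of the previous work shows that particular aspherical manifolds need many cells. M. Gromov \cite{Gromov} bounded the number of $1$-cells of a closed hyperbolic manifold from below in terms of its injectivity radius, and G. Avramidi and T. Delzant \cite{AvramidiDelzant} did so for cells of every intermediate dimension. A. Pajitnov \cite{Pajitnov} studied Gromov's question on Morse numbers of finite covers. See \cite{MTW} for recent work on Morse complexity. These results do not constrain all aspherical manifolds of a given dimension at once.

\medskip

\textbf{Small examples.} Aspherical manifolds can have little homology. By Kostant's theorem \cite{Kostant}, the nilmanifold of $r \times r$ unitriangular matrices has dimension $r(r-1)/2$ and total rational Betti number $r!$. The construction closest to ours is that of S. Cappell and J. Shaneson \cite{CappellShaneson}. They considered matrices $A \in \mathrm{SL}_m(\Z)$ such that $\Lambda^k A - 1$ is invertible over $\Z$ for $0<k<m$, and found some for small $m$. The mapping torus of such a matrix has the homology of $S^1 \times S^m$. However, untwisted homology gives no upper bound on the number of critical points. The Morse inequalities hold for every local system over every field, and beyond them lie questions on generators of modules and on stably free modules. As for cells, K. Brown and R. Geoghegan \cite{BrownGeoghegan} showed that Thompson's group $F$ has a classifying space with two cells in each positive dimension. That space is infinite dimensional, and one can view our examples as closed manifolds with a similar behaviour.

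\medskip

\textbf{Outline of the method.} We work with the group $\Gamma = \Z^m \rtimes_A \Z$. Its standard resolution has rank $\binom{m+1}{k}$ in degree $k$, and we shrink it using three ingredients.

\medskip

\begin{enumerate}
\item \textit{A sieve.} We ask that the eigenvalues of every $\Lambda^k A$ have multiplicity at most four modulo every prime. Unlike the Cappell--Shaneson condition, this only fails in codimension at least two. It can therefore be achieved at all primes simultaneously, for every $m$.

\medskip

\item \textit{Dimension-free module theory.} The general theorems of J. T. Stafford on generators and stable range \cite{Stafford77,Stafford81} have an error term given by the Krull dimension, which for $\Z[\Gamma]$ grows with $m$; compare \cite[Section 7]{CrowleySixt}. We replace it by a constant. Following the strategy of Stafford's work on Weyl algebras \cite{Stafford78}, we show that three elements generate a torsion module up to a two-sided ideal. A theorem of G. Bergman \cite{Bergman} shows that there are few such ideals.

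\medskip

\item \textit{Handle theory.} A small resolution and a small presentation together produce a small handle decomposition. To get a presentation of bounded size we add a second monodromy $1+A$, using an idea of G. Baumslag \cite{Baumslag}.
\end{enumerate}

\medskip

\textbf{Main results.} The first one bounds the number of critical points of each index, uniformly in the dimension.

\begin{theoremintro}[Theorem \ref{thm: bounded}]
For every $n \geq 1$, there exists a closed orientable aspherical smooth $n$-manifold with a Morse function that has at most $89$ critical points of each index. For $n \geq 7$, it can be chosen to be a bundle over $T^2$ with fiber $T^{n-2}$.
\end{theoremintro}

In particular, there are polycyclic groups of every cohomological dimension whose classifying spaces have at most $89$ cells in each dimension. For the total number of critical points, bundles over the circle give a better constant.

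\begin{theoremintro}[Theorem \ref{thm: linear}]
For every $n \geq 1$, we have
\[
n+1 \leq \mu(n) \leq 28n+8~.
\]
\end{theoremintro}

We have not tried to optimize the constants, and we do not determine the exact value of $\mu(n)$. The last section contains a lower bound $2n$ that holds whenever $\Z[\pi]$ has no zero divisors, together with examples showing that our upper bounds do not survive passing to finite covers.

\subsection*{Conventions}
Manifolds are smooth and connected. Modules are left modules unless otherwise stated, and chain complexes are graded homologically. A module over a domain is \textit{torsion} if each of its elements is killed by a non-zero element of the ring. We will use several times that the map $\A^m_\Z \longrightarrow \A^m_\Z$ which sends $(\lambda_1,\dots,\lambda_m)$ to the monic polynomial $\prod (x-\lambda_i)$ is finite and surjective. Hence symmetric closed conditions on the roots are closed conditions on the coefficients, of the same dimension.

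\section{Monodromies with small multiplicities}

In this section we construct the matrices $A$, and the groups and manifolds attached to them. We fix an integer $m \geq 5$ until the last section.

\subsection{Spread polynomials}
Let $\PP$ be the scheme of monic polynomials $f$ of degree $m$ such that $f(0) = f(-1) = (-1)^m$. In terms of the roots, these conditions read $\prod \lambda_i = \prod (1+\lambda_i) = 1$. Such a polynomial can be written uniquely as
\[
f = x^{m-1}(x+1) + (-1)^m + x(x+1)\,r(x)~, \qquad \deg r \leq m-3~,
\]
so $\PP$ is an affine space $\A^{m-2}_\Z$.

\begin{definition}[Spread polynomial]
Let $f$ be a monic polynomial of degree $m$ over a field, with roots $\lambda_1, \dots, \lambda_m$ listed with multiplicities. It is \textit{spread} if, for every $k$, no five distinct subsets $I \subseteq \{1,\dots,m\}$ of cardinality $k$ have the same product $\lambda_I = \prod_{i \in I} \lambda_i$.
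\end{definition}

If $A$ has characteristic polynomial $f$, this says that all the eigenvalues of all the $\Lambda^k A$ have algebraic multiplicity at most four.

\begin{lemma}\label{lemma: codimension}
The polynomials which are not spread form a closed subset $\BB \subset \PP$, and $\BB(\C)$ has codimension at least two in $\PP(\C)$.
\end{lemma}

\begin{proof}
The condition is closed on the roots. Let $I_1, \dots, I_5$ be distinct subsets of the same cardinality, viewed as vectors in $\{0,1\}^m$. An affine plane projects injectively to some pair of coordinates, so it contains at most four such vectors. Thus the differences $I_j - I_1$ span a lattice of rank at least three. Their coordinates sum to zero, so together with $(1,\dots,1)$ they span a lattice of rank at least four. The equations $\lambda_{I_1} = \dots = \lambda_{I_5}$ and $\prod \lambda_i = 1$ therefore define a subgroup of $(\C^\times)^m$ of dimension at most $m-4$.
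\end{proof}

\begin{lemma}\label{lemma: local}
For every prime $p$, there is a spread polynomial in $\PP(\F_p)$ which has an irreducible factor of degree $m-2$.
\end{lemma}

\begin{proof}
Let $d = m-2$, let $\lambda$ be a generator of $\F_{p^d}^\times$ and let $g$ be its minimal polynomial. The roots of $g$ are the $\lambda^{p^i}$ for $0 \leq i < d$. The integers $\sum_{i \in I} p^i$ are distinct and lie in $[0,p^d-1]$. Two of them can be congruent modulo $p^d-1$ only if one of the two subsets is empty and the other is not. So subsets of roots of $g$ of the same cardinality have distinct products.

Since $g(0)$ and $g(-1)$ are non-zero, there is a monic quadratic polynomial $h$ such that $gh$ lies in $\PP(\F_p)$. A subset of the roots of $gh$ is determined by its cardinality, its product, and which of the two roots of $h$ it contains. The last datum has four possible values.
\end{proof}

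\subsection{From local to global}
The next lemma is a standard form of strong approximation, compare \cite{Ekedahl}. We include its proof.

\begin{lemma}\label{lemma: sieve}
Let $B \subset \A^r_\Z$ be a closed subset such that $\dim B(\C) \leq r-2$ and $B(\F_p) \neq \F_p^r$ for every prime $p$. The points of $\Z^r$ which lie outside $B$ modulo every prime are Zariski dense in $\C^r$.
\end{lemma}

\begin{proof}
Let $H \subset \C^r$ be a proper closed subset, and choose $a \in \Z^r$ outside $H \cup B(\C)$. The set $\Sigma$ of primes modulo which $a$ lies in $B$ is finite. The vectors $c(b-a)$, with $c \in \C$ and $b \in B(\C)$, are contained in a proper closed subset of $\C^r$. Congruence classes are Zariski dense, so we can choose $v \in \Z^r$ outside this subset such that $a+v$ lies outside $B$ modulo every $p \in \Sigma$.

The line $a + \C v$ misses $B(\C)$. By the Nullstellensatz, there is an integer $D \neq 0$ such that this line misses $B$ modulo every prime not dividing $D$. Let $c$ be an integer congruent to $1$ modulo the primes of $\Sigma$, and to $0$ modulo the other primes dividing $D$. Then $a+cv$ lies outside $B$ modulo every prime. There are infinitely many such $c$, and all but finitely many satisfy $a+cv \notin H$.
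\end{proof}

\begin{definition}[Admissible polynomial]
A polynomial $f \in \PP(\Z)$ is \textit{admissible} if
\begin{enumerate}
\item it is spread modulo every prime,
\item it is irreducible over $\Q$, and $\lambda_i/\lambda_j$ is never a root of unity for $i \neq j$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop: admissible}
Admissible polynomials exist.
\end{proposition}

\begin{proof}
Let $f_2 \in \PP(\F_2)$ be given by Lemma \ref{lemma: local}. We apply Lemma \ref{lemma: sieve} to the union of $\BB$ and of the points of $\PP(\F_2)$ different from $f_2$. By Lemmas \ref{lemma: codimension} and \ref{lemma: local}, the polynomials $f \in \PP(\Z)$ which satisfy $(1)$ and reduce to $f_2$ are Zariski dense. It remains to see that those which fail $(2)$ lie in a proper closed subset.

If such an $f$ is reducible, it has a monic integral factor of degree one or two, which takes the values $\pm 1$ at $0$ and $-1$. There are finitely many such factors, and their roots differ from $0$ and $-1$. Vanishing at one of these roots defines a hyperplane of $\PP(\C)$.

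If $\lambda_i/\lambda_j$ is a root of unity, it has degree at most $m^2$ over $\Q$, which leaves finitely many possibilities. This is again a closed condition, and it is proper as soon as some point of $\PP(\C)$ has roots with distinct absolute values. Take large distinct real numbers $\lambda_1, \dots, \lambda_{m-2}$, put $\varepsilon = \prod \lambda_i^{-1}$ and $\varepsilon' = \prod (1+\lambda_i)^{-1}$, and add the two roots of $x^2 + (1+\varepsilon-\varepsilon')x + \varepsilon$. These are close to $-1$ and $0$, and the resulting polynomial lies in $\PP(\C)$.
\end{proof}

\subsection{The groups and the manifolds}
From now on, $f$ is an admissible polynomial. Let $W = \Z[x]/(f) \cong \Z^m$ and let $A$ be the multiplication by $x$. Both $A$ and $1+A$ have determinant one. For $j \geq 1$, the eigenvalues $\lambda_i^j$ of $A^j$ are distinct and Galois conjugate. Hence \textit{every power $A^j$ acts irreducibly on $W \otimes \Q$}. In particular, $A^j-1$ has finite cokernel.

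\begin{notation}
We consider the groups
\[
\Gamma = W \rtimes \langle t \rangle~, \qquad G = \Gamma \rtimes \langle z \rangle = W \rtimes \Z^2~,
\]
where $t$ acts on $W$ by $A$, and where $z$ commutes with $t$ and acts on $W$ by $1+A$. The same matrices act on the torus $T^m = (W \otimes \R)/W$, and we set
\[
M_\Gamma = (T^m \times \R)/\Z~, \qquad M_G = (T^m \times \R^2)/\Z^2~.
\]
These are closed orientable aspherical manifolds of dimensions $m+1$ and $m+2$, with fundamental groups $\Gamma$ and $G$.
\end{notation}

\begin{lemma}\label{lemma: presentations}
The group $\Gamma$ has a presentation with $2$ generators and $m$ relations. The group $G$ has a presentation with $3$ generators and $4$ relations.
\end{lemma}

\begin{proof}
Write $f = \sum c_i x^i$, $a_i = t^i a t^{-i}$ and $\rho = a_0^{c_0} \cdots a_m^{c_m}$. We claim that
\begin{align*}
\Gamma &= \langle\, a,t \mid \rho,~ [a_0,a_1], \dots, [a_0,a_{m-1}] \,\rangle~, \\
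G &= \langle\, a,t,z \mid \rho,~ [a_0,a_1],~ [t,z],~ z a z^{-1} = a_0 a_1 \,\rangle~.
\end{align*}
Sending $a$ to $1 \in W$ defines surjections from the right-hand sides onto $\Gamma$ and $G$. They are isomorphisms as soon as the normal closure of $a$ is abelian: it is then a cyclic module over $\Z[x^{\pm 1}]/(f) = W$, respectively over $\Z[x^{\pm 1},(1+x)^{-1}]/(f) = W$.

In the first group, $a_0, \dots, a_{m-1}$ commute. Since $c_0$ and $c_m$ are $\pm 1$, the conjugates of $\rho$ show that every $a_i$ lies in the subgroup they generate.

For the second group we use the argument of \cite{Baumslag}. Suppose that $a_i$ and $a_j$ commute whenever $|i-j| \leq l$, where $l \geq 1$. Conjugating $[a_0,a_l] = 1$ by $z$ gives $[a_0a_1,a_la_{l+1}] = 1$, and therefore $[a_0,a_{l+1}]=1$. So the $a_i$ generate an abelian subgroup $U$. We have $zUz^{-1} \subseteq U$, and the normal closure of $a$ is the increasing union of the $z^{-j}Uz^j$.
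\end{proof}

\section{Modules over the group ring}

We now prove generation and cancellation theorems over $\Z[\Gamma]$ whose constants do not depend on $m$. Only the irreducibility of the powers of $A$ is used here.

\subsection{First definitions}
Let $\kk$ be $\Z$ or $\F_p$. We write $W$ multiplicatively and we put $S = \kk[W]$ and $R = \kk[\Gamma]$. Let $\sigma$ be the automorphism of $S$ induced by $A$. Elements of $R$ are finite sums $\sum a_i t^i$ with $a_i \in S$, and $ta = \sigma(a)t$. The ring $R$ is a noetherian domain. In particular, two non-zero left ideals have a non-zero intersection.

An ideal $\fa$ of $S$ is \textit{invariant} if $\sigma(\fa) = \fa$. Since $S$ is noetherian, either of the two inclusions implies the other. In this case $\fa R = R \fa$ is a two-sided ideal.

\begin{definition}[Small module]
An $R$-module is \textit{small} if it is killed by a non-zero invariant ideal of $S$.
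\end{definition}

\begin{lemma}\label{lemma: two-sided}
Every non-zero two-sided ideal of $R$ contains a non-zero element of $S$.
\end{lemma}

\begin{proof}
Choose a non-zero element $r = \sum a_i t^i$ of the ideal with as few terms as possible. We can assume that $a_0 \neq 0$. Suppose that $a_j \neq 0$ for some $j \neq 0$, and choose $w \in W$ with $\sigma^j(w) \neq w$. Then
\[
\sigma^j(w)\,r - r\,w = \sum a_i\,(\sigma^j(w) - \sigma^i(w))\,t^i
\]
is non-zero and has fewer terms, a contradiction.
\end{proof}

\subsection{Three generators}
For a left ideal $\fl$ of $R$, let $\lc(\fl)$ be the set of $a \in S$ such that $\fl$ contains an element of the form $a + \sum_{i<0} a_i t^i$. It is an ideal of $S$.

\begin{lemma}\label{lemma: leading}
Let $\delta \in R$ be non-zero. There exists $x \in R$ such that $\lc(R\delta + R\delta x)$ contains a non-zero invariant ideal.
\end{lemma}

\begin{proof}
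Choose $x$ such that $\fb = \lc(R\delta + R\delta x)$ is maximal among the ideals of this form. Finitely many generators of $\fb$ are the leading terms of elements $y_i \delta + y_i' \delta x$ of degree zero in $t$. Replacing $x$ by $x + t^{-N}$ changes these elements by $y_i'\delta t^{-N}$, which has negative degree for $N$ large. Therefore $\fl_N = R\delta + R\delta(x+t^{-N})$ satisfies $\lc(\fl_N) \supseteq \fb$ for $N$ large, and equality holds by maximality.

Choose $y \neq 0$ such that $y \delta x \in R\delta$. Then $\fl_N$ contains $y \delta t^{-N}$. Let $c\,t^e$ be the term of highest degree of $y\delta$. The element $t^{N-e} y \delta t^{-N}$ shows that $\sigma^{N-e}(c) \in \fb$. So $\fb$ contains the ideal generated by the $\sigma^i(c)$ for all sufficiently large $i$, which is non-zero and invariant.
\end{proof}

The argument in the next lemma comes from \cite[Section 1]{Stafford78}.

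\begin{lemma}\label{lemma: generic}
Let $\delta \in R$ be non-zero. There exists $x \in R$ such that $R\delta + R\delta x$ contains a non-zero element of $S$.
\end{lemma}

\begin{proof}
Let $L$ be the fraction field of $S$ and let $R_L = \bigoplus L t^i$ be the corresponding localization of $R$. Let $V$ be an $R_L$-module of finite dimension over $L$, and let $V^0$ be an $R$-submodule which spans it over $L$. We show by induction on $\dim V$ that $V = R_L \delta v$ for some $v \in V^0$.

Suppose that $V \neq 0$ and let $V_1$ be a simple submodule. By induction, there is $v \in V^0$ with $R_L \delta v + V_1 = V$. The vectors $t^i \delta v$ are linearly dependent over $L$, so $y \delta v = 0$ for some non-zero $y \in R$. The $R$-module $V_1 \cap V^0$ is non-zero and has no $S$-torsion, hence it is faithful by Lemma \ref{lemma: two-sided}. Choose $v_1 \in V_1 \cap V^0$ with $y \delta v_1 \neq 0$. The submodule $R_L \delta(v+v_1)$ contains $y\delta v_1$. Thus it contains $V_1$, then $\delta v$, and it is equal to $V$.

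We apply this to $V = R_L/R_L\delta$ and to the image $V^0$ of $R$. This gives $x \in R$ with $R_L \delta + R_L \delta x = R_L$, and we conclude by clearing denominators.
\end{proof}

\begin{proposition}\label{prop: three}
Let $\delta \in R$ be non-zero. There exist $x_1,x_2,x_3 \in R$ such that the module $R/(R\delta x_1 + R\delta x_2 + R\delta x_3)$ is small.
\end{proposition}

\begin{proof}
Take $x_1 = 1$, and let $x_2$ and $x_3$ be given by Lemmas \ref{lemma: leading} and \ref{lemma: generic}. The left ideal $\fl = \sum R \delta x_i$ contains a non-zero $c \in S$, and $\lc(\fl)$ contains a non-zero invariant ideal $\fa$. Let $E = R/\fl$, with generator $e$. We put
\[
E_j = \sum_{0 \leq i \leq j} S\,t^i e~, \qquad E_\infty = \bigcup_{j \geq 0} E_j~.
\]
The elements of $E$ killed by some power of $\fa$ form a submodule $T$. It is finitely generated, so it is killed by a single power $\fa^N$.

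Finitely many generators of $\fa$ are leading terms of elements of $\fl$ whose degrees lie in $[-D,0]$, for some $D \geq 1$. Multiplying these elements by $t^j$ and using $\sigma^j(\fa) = \fa$, we get $\fa E_j \subseteq E_{j-1}$ for $j \geq D$. Moreover, $E_{D-1}$ is killed by $c' = c\,\sigma(c) \cdots \sigma^{D-1}(c)$. Hence $c' E_\infty \subseteq T$, and the ideal
\[
\fb = \{\, b \in S \mid b E_\infty \subseteq T \,\}
\]
is non-zero. Since $tE_\infty \subseteq E_\infty$, we have $\sigma^{-1}(\fb) \subseteq \fb$, so $\fb$ is invariant. Finally, $E$ is the union of the $t^{-j}E_\infty$. Thus $\fb E \subseteq T$, and $\fa^N \fb$ kills $E$.
\end{proof}

\begin{corollary}\label{cor: three}
Let $E$ be a torsion $R$-module generated by $e_1, \dots, e_r$, with $r \geq 3$. After adding suitable linear combinations of $e_4, \dots, e_r$ to $e_1, e_2, e_3$, the quotient of $E$ by $U = Re_1+Re_2+Re_3$ is small.
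\end{corollary}

\begin{proof}
We treat $e_4, \dots, e_r$ one at a time. Suppose that some non-zero invariant ideal $\fa$ satisfies $\fa e_j \subseteq U$ for $4 \leq j < l$. Choose $\delta \neq 0$ which kills $e_1,e_2,e_3$. By Proposition \ref{prop: three}, some left ideal $\sum R \delta x_i$ contains $\fb R$, where $\fb$ is non-zero and invariant. Let $U'$ be generated by the three elements $e_i' = e_i + x_i e_l$. It contains $\delta e_i' = \delta x_i e_l$, so it contains $\fb R e_l$. Since $U \subseteq U' + Re_l$, we get $\fb\fa\, e_j \subseteq U'$ for $4 \leq j \leq l$.
\end{proof}

\subsection{Invariant ideals}
We use the following theorem, which applies to $A$ because all its positive powers are irreducible over $\Q$.

\begin{theorem}[{\cite{Bergman}, see also \cite[Chapter 9]{Passman}}]\label{thm: Bergman}
Let $K$ be a field, and let $H$ be a group of automorphisms of a lattice $W$ such that all the subgroups of finite index of $H$ act irreducibly on $W \otimes \Q$. Every non-zero $H$-invariant ideal of $K[W]$ has finite codimension.
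\end{theorem}

\begin{notation}
For $N \geq 1$, we denote by $\fc_N$ the invariant ideal generated by the $w^N-1$ for $w \in W$. Notice that $\fc_{N'} \subseteq \fc_N$ when $N$ divides $N'$.
\end{notation}

\begin{lemma}\label{lemma: invariant ideals}
Every non-zero invariant ideal of $\F_p[W]$ contains some $\fc_N$. Every non-zero invariant ideal of $\Z[W]$ contains $q\,\fc_N^j$ for some positive integers $q$, $N$ and $j$.
\end{lemma}

\begin{proof}
In the first case the quotient ring is finite by Theorem \ref{thm: Bergman}, so $W$ has finite image in it. In the second case, let $\fa$ be the ideal. The quotient of $\Q[W]$ by the radical of $\fa\Q[W]$ is a finite product of number fields. Some power $\sigma^l$ with $l \geq 1$ acts trivially on it. Since $A^l-1$ has finite cokernel, $W$ again has finite image. Therefore $\fc_N^j \subseteq \fa\Q[W]$ for some $N$ and $j$, and we clear denominators.
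\end{proof}

For the rest of the paper, $S = \Z[W]$ and $R = \Z[\Gamma]$.

\begin{definition}[Everywhere torsion module]
An $R$-module $E$ is \textit{everywhere torsion} if it is torsion, and if $E/pE$ is a torsion $\F_p[\Gamma]$-module for every prime $p$.
\end{definition}

This property passes to quotients. By an \textit{elementary operation} on a family of elements of a module, we mean adding to one of them a left multiple of another one.

\begin{proposition}\label{prop: six}
Let $E$ be an everywhere torsion module generated by $e_1, \dots, e_r$, with $r \geq 6$. After elementary operations, the quotient $E/(Re_1 + \dots + Re_6)$ is killed by a power of some $\fc_N$.
\end{proposition}

\begin{proof}
By Corollary \ref{cor: three} and Lemma \ref{lemma: invariant ideals}, we can assume that $E' = E/(Re_1+Re_2+Re_3)$ is killed by $q\,\fc_N^j$. For each prime $p$ dividing $q$, we apply Corollary \ref{cor: three} over $\F_p$ to $E'/pE'$ and to its generators $e_4, \dots, e_r$. By the Chinese remainder theorem, the resulting modifications of $e_4,e_5,e_6$ can be lifted simultaneously to $R$.

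Let $E'' = E/(Re_1 + \dots + Re_6)$. By Lemma \ref{lemma: invariant ideals}, after replacing $N$ by a multiple we have $\fc_N E'' \subseteq pE''$ for every $p$ dividing $q$. If $q$ is a product of $l$ primes, counted with multiplicities, then $\fc_N^l E'' \subseteq qE''$. Hence $\fc_N^{l+j}E'' = 0$.
\end{proof}

\subsection{Generation and cancellation}
The ring $R/\fc_N R$ is the group ring of a virtually cyclic group. It is a finite algebra over a central subring $\Z[t^{\pm l}]$, which has Krull dimension two, and its simple modules are finite. We can apply two classical results to it.

\begin{theorem}[{\cite{Swan,EisenbudEvans}, \cite{Bass}}]\label{thm: Swan and Bass}
Let $\Lambda$ be a commutative noetherian ring of Krull dimension $d$, and let $Q$ be a $\Lambda$-algebra which is finitely generated as a $\Lambda$-module.
\begin{enumerate}
\item Let $E$ be a finitely generated $Q$-module. If $E_\fm$ is generated by $g$ elements over $Q_\fm$ for every maximal ideal $\fm$ of $\Lambda$, then $E$ is generated by $g+d$ elements.
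\item Suppose that $r_1, \dots, r_l$ generate $Q$ as a left ideal, with $l \geq d+2$. After adding to $r_1, \dots, r_{d+1}$ suitable left linear combinations of the other elements, $r_1, \dots, r_{d+1}$ generate $Q$ as a left ideal.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm: generation}
Let $E$ be a finitely generated everywhere torsion $R$-module. Suppose that $|\Hom_R(E,V)| \leq |V|^4$ for every finite simple $R$-module $V$. Then $E$ is generated by $12$ elements.
\end{theorem}

\begin{proof}
By Proposition \ref{prop: six}, there are six elements of $E$ such that the quotient $E''$ by the submodule they generate is killed by a power of $\fc_N$. By Nakayama's lemma, it suffices to show that $\overline{E} = E''/\fc_N E''$ is generated by six elements over $Q = R/\fc_N R$. The hypothesis says that each simple module occurs in the largest semisimple quotient of $\overline{E}_\fm$ at most as often as in that of $Q_\fm^4$. Since $Q_\fm$ is semilocal, $\overline{E}_\fm$ is generated by four elements. We conclude by Theorem \ref{thm: Swan and Bass}$(1)$.
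\end{proof}

\begin{theorem}\label{thm: cancellation}
Every finitely generated stably free $R$-module of rank at least $10$ is free.
\end{theorem}

\begin{proof}
Let $r_1, \dots, r_l$ generate $R$ as a left ideal, with $l \geq 11$. We show that elementary operations bring this column to $(1,0,\dots,0)$. It follows that a right module $P$ with $P \oplus R \cong R^l$ is free, and the theorem for right modules follows by induction. Inversion in $\Gamma$ exchanges left and right modules.

The integer coefficients of $r_1, \dots, r_l$ have no common prime factor. Replace $r_1$ by $r_1 + \sum_{i \geq 2} t^{N_i} r_i$, where the $N_i$ are chosen so that the summands have disjoint supports in $\Gamma$. Now $r_1$ is non-zero modulo every prime. So $R/Rr_1$ is everywhere torsion, and it is generated by the classes of $r_2, \dots, r_l$. By Proposition \ref{prop: six}, we can assume that
\[
Rr_1 + \dots + Rr_7 \supseteq \fc_N^j R~.
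\]
By Theorem \ref{thm: Swan and Bass}$(2)$, after modifying $r_8,r_9,r_{10}$ alone, these three elements generate $R/\fc_N R$ as a left ideal. They then generate $R/\fc_N^j R$ by Nakayama's lemma. Hence $r_1, \dots, r_{10}$ generate $R$. We can now turn $r_{11}$ into $1$, use it to make $r_1$ equal to $1$, and clear the other entries.
\end{proof}

\section{Small free resolutions}

Here we resolve the trivial $R$-module by everywhere torsion modules, and we arrange that they satisfy the hypothesis of Theorem \ref{thm: generation}. This is where spread polynomials come in.

\subsection{Algebraic mapping tori}
Let $H = H_0 \rtimes \langle t \rangle$ be a group, let $\sigma$ be the conjugation by $t$ on $\Z[H_0]$, and let $K$ be a resolution of $\Z$ by finitely generated free $\Z[H_0]$-modules. A \textit{monodromy} of $K$ is a chain map $\tau: K \longrightarrow K$ which induces the identity of $\Z$ and satisfies $\tau(ax) = \sigma(a)\tau(x)$. Monodromies exist by the comparison theorem for resolutions. Each one defines a $\Z[H]$-linear endomorphism
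\[
\varphi: \Z[H] \otimes_{\Z[H_0]} K \longrightarrow \Z[H] \otimes_{\Z[H_0]} K~, \qquad \varphi(r \otimes x) = r \otimes x - rt^{-1} \otimes \tau(x)~.
\]

\begin{lemma}\label{lemma: mapping torus}
The map $\varphi$ is injective, and it remains so modulo every prime. Both its mapping cone and its cokernel are resolutions of the trivial $\Z[H]$-module $\Z$.
\end{lemma}

\begin{proof}
The source of $\varphi$ is $\bigoplus_i t^i \otimes K$, and $\varphi$ preserves the highest non-zero component of every element. This proves the first assertion. The source is also a resolution of $\Z[t^{\pm 1}]$, on which $\varphi$ induces the multiplication by $1-t^{-1}$. The second assertion follows from the long exact sequence in homology.
\end{proof}

Let now $K$ be the Koszul resolution of $\Z$ over $S$. The module $K_k$ is free of rank $\binom{m}{k}$, and $\Z \otimes_S K$ is the exterior algebra $\Lambda^* W$ with zero differential. Every monodromy induces the map $\Lambda^k A$ on $\Lambda^k W = H_k(W;\Z)$.

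Given a monodromy $\tau$, let $E_k$ be the cokernel of $\varphi$ in degree $k$. We have exact sequences
\begin{equation}\label{eq: presentation}
0 \longrightarrow R^{\binom{m}{k}} \longrightarrow R^{\binom{m}{k}} \longrightarrow E_k \longrightarrow 0~,
\end{equation}
\begin{equation}\label{eq: resolution}
0 \longrightarrow E_m \longrightarrow \cdots \longrightarrow E_0 \longrightarrow \Z \longrightarrow 0~.
\end{equation}
The sequence \eqref{eq: presentation} stays exact modulo every prime. Comparing ranks, we see that $E_k$ is everywhere torsion.

\subsection{Choice of the monodromy}
The modules $E_k$ depend on $\tau$. The polynomial $f$ controls them at the trivial character of $W$, and the freedom in the choice of $\tau$ takes care of the other characters.

\begin{proposition}\label{prop: monodromy}
There exists a monodromy $\tau$ of $K$ such that $|\Hom_R(E_k,V)| \leq |V|^4$ for every $k$ and every finite simple $R$-module $V$.
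\end{proposition}

\begin{proof}
Fix bases of the $K_k$ and a monodromy $\tau_0$. Let $T_{k,d}$ be the matrix over $S$ whose columns are the images of the basis of $K_k$ under $\tau_0^d$. Let $Z \subseteq \operatorname{Spec} S$ be the set of primes at which, for some $k$ and some $1 \leq d < 2^m$, the matrix $T_{k,d}$ has an eigenvalue of algebraic multiplicity greater than $4d$. Eigenvalues are taken in an algebraic closure of the residue field. The set $Z$ is closed.

Let $I$ be the augmentation ideal of $S$. Modulo a maximal ideal $(p,I)$, the matrix $T_{k,d}$ becomes $(\Lambda^k A)^d$. An element of a field has at most $d$ roots of order $d$, and $f$ is spread modulo $p$, so $(p,I)$ is not in $Z$. Thus $I$ and the ideal of $Z$ are comaximal. Choose $u \in 1+I$ which vanishes on $Z$. Then $\tau = u\,\tau_0$ is a monodromy, and
\[
\tau^d = u\,\sigma(u) \cdots \sigma^{d-1}(u)\,\tau_0^d~.
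\]

\medskip

We show that $\tau$ has the required property. A finite simple module is killed by a prime $p$. Let $\F$ be an algebraic closure of $\F_p$. By extension of scalars, it suffices to prove that
\[
\dim_\F \Hom_R(E_k,V) \leq 4 \dim_\F V
\]
for every finite dimensional $\F[\Gamma]$-module $V$. By left exactness, we can assume that $V$ is simple.

The module $V$ contains an eigenvector for $S$, of character $\chi: S \longrightarrow \F$. The element $t$ permutes the eigenspaces, so the orbit of $\chi$ under $\sigma$ has a finite cardinality $d$. Choose an eigenvector $v$ of $t^d$ in the eigenspace of $\chi$, with eigenvalue $\alpha \neq 0$. Since $V$ is simple, $v, tv, \dots, t^{d-1}v$ is a basis of $V$.

An element of $\Hom_R(E_k,V)$ is an $S$-linear map $h: K_k \longrightarrow V$ such that $h(\tau x) = t\,h(x)$. Writing $h(x) = \sum_{i<d} h_i(x)\,t^i v$, this condition becomes
\[
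h_{i+1}(\tau x) = h_i(x) \quad (0 \leq i < d-1)~, \qquad h_0(\tau x) = \alpha\, h_{d-1}(x)~.
\]
Therefore $h_0$ determines $h$, and $h_0(\tau^d x) = \alpha\,h_0(x)$. Since $h_0(ax) = \chi(a)h_0(x)$ for $a \in S$, we can view $h_0$ as a row vector of length $\binom{m}{k}$ which satisfies
\[
c\; h_0 \cdot \chi(T_{k,d}) = \alpha\, h_0~, \qquad \text{where } c = \chi\big(u\,\sigma(u) \cdots \sigma^{d-1}(u)\big)~.
\]
If $d \geq 2^m$, the solutions form a space of dimension at most $\binom{m}{k} \leq d$. If $c = 0$, then $h_0=0$. In the remaining case, $d < 2^m$ and $\ker \chi \notin Z$. The eigenvalue $\alpha/c$ of $\chi(T_{k,d})$ then has multiplicity at most $4d = 4\dim V$.
\end{proof}

\subsection{The resolutions}

\begin{theorem}\label{thm: resolutions}
The trivial module $\Z$ has a free resolution over $\Z[\Gamma]$, concentrated in degrees $0, \dots, m+1$, with ranks
\[
12,~24,~24,~\dots,~24,~12~.
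\]
It has a free resolution over $\Z[G]$, concentrated in degrees $0, \dots, m+2$, with ranks
\[
12,~36,~48,~48,~\dots,~48,~36,~12~.
\]
\end{theorem}

\begin{proof}
Choose $\tau$ as in Proposition \ref{prop: monodromy}. By Theorem \ref{thm: generation}, there is a surjection from $R^{12}$ onto $E_k$. Its kernel is stably free of rank $12$, by Schanuel's lemma applied to \eqref{eq: presentation}. It is therefore free by Theorem \ref{thm: cancellation}. So $E_k$ has a resolution $P^{k} = (R^{12} \longrightarrow R^{12})$ of length one.

We assemble these resolutions along \eqref{eq: resolution}. The truncation $E_{\leq k}$ is the mapping cone of $E_k[k-1] \longrightarrow E_{\leq k-1}$. Suppose that $E_{\leq k-1}$ receives a quasi-isomorphism from a bounded free complex $F$. The above map lifts up to homotopy to a map $P^k[k-1] \longrightarrow F$, whose cone is a free complex quasi-isomorphic to $E_{\leq k}$. By induction, we get a free resolution of $\Z$ given by $P^j_0 \oplus P^{j-1}_1$ in degree $j$.

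The resolution over $\Z[G]$ is the mapping cone of Lemma \ref{lemma: mapping torus}, applied to this resolution and to $G = \Gamma \rtimes \langle z \rangle$.
\end{proof}

\section{From chain complexes to Morse functions}

The material of this section is classical in substance, see \cite{Wall,Sharko} and compare \cite{Damian,MTW}. We give the argument because we need a precise count in each index. Chain complexes of manifolds are always those of their universal covers.

\subsection{Realization on a cobordism}
We rely on the handle moves from the proof of the $s$-cobordism theorem, see \cite{Kervaire} or \cite[Chapter 1]{Lueck}. Let $Y$ be a compact cobordism of dimension $n \geq 6$ between connected closed manifolds $\partial_- Y$ and $\partial_+ Y$. Suppose that both inclusions induce isomorphisms onto $\pi = \pi_1(Y)$. Then $Y$ has a handle decomposition on $\partial_- Y$ with indices in $[2,n-2]$. Its chain complex is a based free complex over $\Z[\pi]$, and the following changes of it are realized by changes of the decomposition.

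\begin{enumerate}
\item Adding or removing a based direct summand $\Z[\pi] \xrightarrow{\,1\,} \Z[\pi]$ placed in degrees $j+1$ and $j$, where $2 \leq j \leq n-3$. We call such a complex \textit{elementary}.
\item Changing the basis in some degree by an elementary matrix, or by a diagonal matrix with entries in $\pm\pi$.
\end{enumerate}

\begin{lemma}\label{lemma: realization}
Suppose moreover that $\Wh(\pi) = 0$. Let $D$ be a finitely generated free complex, concentrated in degrees $[2,n-2]$ and homotopy equivalent to $C_*(Y,\partial_- Y)$. Then $Y$ has a handle decomposition on $\partial_- Y$ with $\operatorname{rank} D_j$ handles of index $j$, for every $j$.
\end{lemma}

\begin{proof}
Let $C$ be the complex of a decomposition with indices in $[2,n-2]$, and choose a homotopy equivalence $C \longrightarrow D$. After adding elementary complexes to $C$, we can make it surjective in degrees at least $3$. It is then surjective in degree $2$, since it is surjective on $H_2$. Its kernel is a contractible complex of stably free modules in degrees $[2,n-2]$, and it splits off. This kernel becomes a sum of elementary complexes once we add further ones. We get an isomorphism of complexes
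\[
C \oplus \mathcal{E} \cong D \oplus \mathcal{E}'~,
\]
where $\mathcal{E}$ and $\mathcal{E}'$ are sums of elementary complexes.

Since $\Wh(\pi)=0$, after adding the same elementary complexes to both sides, the two bases differ in each degree by a product of matrices as in $(2)$. We add $\mathcal{E}$ using $(1)$, change the bases using $(2)$, and remove $\mathcal{E}'$ using $(1)$.
\end{proof}

\subsection{Closed manifolds}

\begin{proposition}\label{prop: Morse}
Let $M$ be a closed manifold of dimension $n \geq 7$, with fundamental group $\pi$ such that $\Wh(\pi)=0$. Suppose that
\begin{enumerate}
\item the group $\pi$ has a presentation with $g$ generators and $r$ relations,
\item the complex $C_*(M)$ is homotopy equivalent to a free complex $F$, concentrated in degrees $[0,n]$, with finite ranks $b_0, \dots, b_n$.
\end{enumerate}
Then $M$ has a Morse function whose numbers $c_j$ of critical points of index $j$ are given by $c_j = b_j$ for $4 \leq j \leq n-4$, and by
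\begin{align*}
c_0 &= 1~, & c_1 &= g~, & c_2 &= b_0+b_2+g+r~, & c_3 &= b_1+b_3+1+r~, \\
c_n &= 1~, & c_{n-1} &= g~, & c_{n-2} &= b_n+b_{n-2}+g+r~, & c_{n-3} &= b_{n-1}+b_{n-3}+1+r~.
\end{align*}
In particular, $\sum c_j = \sum b_j + 4(1+g+r)$.
\end{proposition}

\begin{proof}
By general position, $M$ contains two disjoint thickenings $N_-$ and $N_+$ of the presentation complex, whose inclusions induce isomorphisms on fundamental groups. Each of them is a handlebody with one $0$-handle, $g$ handles of index $1$ and $r$ handles of index $2$. Let $Y$ be the closure of their complement, viewed as a cobordism from $\partial N_-$ to $\partial N_+$. Their cores have codimension at least three, so $Y$, $\partial N_-$ and $\partial N_+$ are connected and have fundamental group $\pi$.

Up to homotopy, $C_*(N_- \cup Y)$ is the desuspended cone of $C_*(M) \longrightarrow C_*(N_+,\partial N_+)$, and $C_*(Y,\partial N_-)$ is the cone of $C_*(N_-) \longrightarrow C_*(N_- \cup Y)$. We use $F$ for $M$ and the handle complexes for $N_\pm$. Then $C_*(Y,\partial N_-)$ is homotopy equivalent to a free complex $T$, concentrated in degrees $[0,n]$. Its ranks are the $b_j$, increased by $1,g,r$ in degrees $1,2,3$ and by $1,g,r$ in degrees $n-1,n-2,n-3$.

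The complex $T$ is homotopy equivalent to a complex concentrated in degrees $[2,n-2]$. In particular $H_0(T)=0$, so $T_1 \longrightarrow T_0$ is a split surjection. Remove the resulting summand $T_0 \xrightarrow{\,1\,} T_0$ from degrees $1$ and $0$, and add it back in degrees $2$ and $1$. This gives a homotopy equivalent free complex, in which the rank of degree $0$ has been moved to degree $2$. In the same way, we move the rank of degree $1$ to degree $3$. Applying this procedure to the dual complex, we move the ranks of degrees $n$ and $n-1$ to degrees $n-2$ and $n-3$.

By Lemma \ref{lemma: realization}, the ranks of the resulting complex are realized by a handle decomposition of $Y$. We add the handles of $N_-$ and the dual handles of $N_+$. This gives a handle decomposition of $M$, hence a Morse function, with the stated numbers.
\end{proof}

\section{Aspherical manifolds}

We can now prove the main results. The groups $\Gamma$ and $G$ are poly-$\Z$, so their Whitehead groups vanish by the theorem of F. T. Farrell and W. C. Hsiang \cite{FarrellHsiang}. The chain complex of an aspherical manifold is a free resolution of $\Z$, so it is homotopy equivalent to any other one.

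\subsection{Bundles over the two-dimensional torus}

\begin{theorem}\label{thm: bounded}
For every $n \geq 1$, there exists a closed orientable aspherical $n$-manifold with a Morse function that has at most $89$ critical points of each index. For $n \geq 7$, it can be chosen to be a bundle over $T^2$ with fiber $T^{n-2}$.
\end{theorem}

\begin{proof}
For $n \leq 6$, take the torus, which has a Morse function with $\binom{n}{j} \leq 20$ critical points of index $j$. For $n \geq 7$, choose an admissible polynomial of degree $m = n-2$ by Proposition \ref{prop: admissible}. We apply Proposition \ref{prop: Morse} to $M_G$, with $(g,r) = (3,4)$ by Lemma \ref{lemma: presentations} and with the second resolution of Theorem \ref{thm: resolutions}. The numbers of critical points are
\[
1,~3,~67,~89,~48,~\dots,~48,~89,~67,~3,~1~,
\]
where $48$ occurs $n-7$ times.
\end{proof}

\subsection{The growth of the Morse number}
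We first recall the lower bound, together with a refinement which applies to our examples.

\begin{lemma}\label{lemma: lower}
A Morse function on a closed aspherical $n$-manifold $M$ has at least $n+1$ critical points. If $\Z[\pi_1(M)]$ has no zero divisors, it has at least $2n$.
\end{lemma}

\begin{proof}
The Morse complex $(C,d)$ is a free resolution of $\Z$. If $d_j=0$ for some $1 \leq j \leq n$, then $C_{\leq j-1}$ is already a resolution, which contradicts $H_n(M;\F_2) \neq 0$. So all these differentials are non-zero, and every $C_j$ is non-zero. If $C_j$ has rank one for some $0<j<n$, the identity $d_j d_{j+1} = 0$ exhibits two non-zero elements of the group ring whose product is zero.
\end{proof}

\begin{theorem}\label{thm: linear}
For every $n \geq 1$, we have $n+1 \leq \mu(n) \leq 28n+8$.
\end{theorem}

\begin{proof}
The lower bound is Lemma \ref{lemma: lower}. For $n \leq 6$, the torus gives $\mu(n) \leq 2^n \leq 28n+8$. For $n \geq 7$, we take $m = n-1$ and apply Proposition \ref{prop: Morse} to $M_\Gamma$. We have $(g,r) = (2,n-1)$ by Lemma \ref{lemma: presentations}, and the first resolution of Theorem \ref{thm: resolutions} has total rank $24n$. This gives $24n + 4(n+2)$ critical points.
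\end{proof}

\subsection{Examples and comments}

\begin{example}[Finite covers]
Let $l$ be the order of $A$ modulo $2$. The $l$-fold cyclic cover of $M_\Gamma$ is the mapping torus of $A^l$, which acts trivially on $H_*(T^m;\F_2)$. By the Wang sequence, its total Betti number over $\F_2$ is $2^n$, where $n = m+1$. So a manifold that has a Morse function with $28n+8$ critical points can be finitely covered by one which needs as many as the torus.
\end{example}

\begin{example}[Necessity of the sieve]
Let $B \in \mathrm{SL}_m(\Z)$ be any matrix. Suppose that $\Lambda^k B$ has an eigenspace of dimension $e$ over an algebraic closure of $\F_p$, for a single prime $p$. Twisting by the corresponding rank one local system on the circle, the Wang sequence shows that every Morse function on the mapping torus of $B$ has at least $e$ critical points of index $k$. Some bound on multiplicities at \textit{every} prime is therefore unavoidable.
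\end{example}

\begin{remark}
The group rings of $\Gamma$ and $G$ are domains, so the Morse numbers of $M_\Gamma$ and $M_G$ are at least $2n$ by Lemma \ref{lemma: lower}. We do not know whether the value $2n$ is attained by an aspherical manifold of every dimension, nor whether a linear bound can be achieved by manifolds of non-positive curvature.
\end{remark}

\end{document}
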